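\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Betti numbers for Higgs $G$--bundles]{Betti numbers of the
moduli of parabolic Higgs $G$--bundles for ${\rm SO}(5)$ and $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be ${\rm SO}(5,{\mathbb C})$ or the exceptional group $G_2$. We
compute the Betti numbers of the moduli space of parabolic Higgs
$G$--bundles with small generic weights, on a compact Riemann surface of
any positive genus with any positive number of marked points. The Morse
theory of this moduli space leads to spaces of binary cubic and binary
quadratic forms over the surface. We prove a square root cancellation
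theorem for the generating series of these spaces, and we deduce closed
formulas for the series. In particular, we obtain all the Betti numbers of
a compactified Hurwitz space of triple covers, for every number of branch
points.
\end{abstract}

\maketitle

\section{Introduction}\label{int}

Atiyah and Bott \cite{AB} used Morse theory to find the equivariant Betti
numbers of the space of semistable principal $G$--bundles on a compact
Riemann surface $X$, for every reductive group $G$. The corresponding
problem for Higgs bundles was solved in rank two by Hitchin \cite{Hi} (see
\cite{DWWW} for even degree), and in rank three and coprime degree by
Gothen \cite{Go}. The parabolic versions are in \cite{BY} and \cite{GGM}.
After the work of Garc\'{\i}a-Prada, Heinloth and Schmitt in rank four
\cite{GHS}, the smooth moduli spaces for ${\rm GL}(n)$ were settled by
Schiffmann \cite{Sc} and Mellit \cite{Me1}, \cite{Me2}.

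For a general group, Biswas and Wilkin \cite{BW} took the first step of
this program by proving that the Yang--Mills--Higgs flow converges. There
are now structural results on the cohomology (see \cite{BDIKP}, \cite{Su}),
and the points of generic character varieties have been counted
\cite{KNWG}. These counts do not give the Betti numbers, because the
cohomology of a character variety is not pure. To our knowledge, no formula
for the Betti numbers in general genus has been found for any simple group
outside type $A$.

We find such a formula for ${\rm SO}(5,{\mathbb C})$ and $G_2$, the two
adjoint groups of rank two that are not of type $A$. These groups have no
analog of a coprime degree, and the usual substitute is a generic parabolic
structure. So we fix $k\geq 1$ points of $X$, with small generic weights
(see \eqref{gen}), and let ${\mathcal M}$ be the moduli space of stable
parabolic Higgs $G$--bundles with nilpotent residues. It is a symplectic
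orbifold.

\begin{theorem}\label{main}
Let $G$ be ${\rm SO}(5,{\mathbb C})$ or $G_2$. For every genus $g\geq 1$
and every $k\geq 1$, the Poincar\'e polynomial
$\sum_i b_i({\mathcal M})x^i$ is given by the explicit formula in Theorem
\ref{thm3}. For example, if $g=k=1$, it is
$$
1+3x^2+2x^3+6x^4+6x^5+13x^6+12x^7+27x^8+24x^9+74x^{10}+52x^{11}+68x^{12}
$$
for $G_2$, and it is $2(1+3x^2+2x^3+7x^4+6x^5+22x^6+10x^7+21x^8)$ for
${\rm SO}(5,{\mathbb C})$.
\end{theorem}

Hitchin's Morse function, together with a variation of the stability
condition as in \cite{Th} and \cite{GHS}, reduces the problem to moduli of
bundles, symmetric products of $X$, and two further families of spaces.
These two families are the real difficulty. For ${\rm SO}(5,{\mathbb C})$
they parametrize quadratic forms on rank two bundles (compare \cite{GO}).
For $G_2$ they parametrize cubic forms, which is to say triple covers of
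$X$.

Let $Q_n$ be the moduli space of generically \'etale triple covers of $X$
whose discriminant has degree $2n$. It is a compact orbifold of complex
dimension $2n$, and it contains the Hurwitz space of simply branched
covers. We need its Betti numbers when $n$ is small compared with $g$. Put
\begin{equation}\label{ker}
{\mathcal K}(w,v)\,=\,\frac{1}{1-v/w}+\frac{1}{1-vw}-\frac{2}{1-v}\, .
\end{equation}

\begin{theorem}\label{hur}
For $g\geq 1$, the series $\sum_{n,i}b_i(Q_n)(-w)^{i-2n}t^{2n}$ is equal to
\begin{align*}
E(t)\,&+\sum_{v^2=t^2}\frac{(1-v)^{2g}(1-v^3)^{2g}}{(1-v^2)^2(1-v^4)}
\,{\mathcal K}(w,v)\\
&-\,\frac14\sum_{v^4=t^2}\frac{v^{4g-2}(1-v)^{2g}(1-v^3)^{2g}}
{(1-v^2)(1-v^4)(1-v^6)}\,{\mathcal K}(w,v^3)\, ,
\end{align*}
where
\begin{align*}
E(t)\,=\,&\sum_{v^2=t^2}\Big(\big(6(1-v)^2(1-v+v^2)\big)^{2g-2}
+\big(2(1-v)(1-v^3)\big)^{2g-2}\Big)\\
&+2\big(3(1-t^2)^2\big)^{2g-2}+2\big(3(1+t^2+t^4)\big)^{2g-2}\, .
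\end{align*}
\end{theorem}

To prove this, we regard the series as a rational function of the
cohomological variable $w$. Its poles and residues can be read off from
large $n$. By Poincar\'e duality it is invariant under $w\mapsto 1/w$. Its
value at $w=1$ is a series of Euler characteristics, which finite group
theory computes. The main step is to show that it has no pole at $w=0$ or
$w=\infty$; this follows from Artin vanishing and Hecke modifications at an
auxiliary point. These facts determine the function. In terms of counting
points, the main step says that there is square root cancellation once the
polar terms are removed.

Over a finite field our two series are zeta functions of Shintani's type
\cite{Sh}. Their rationality and their poles are known in that setting
\cite{DW}, \cite{FF}, and they occur in the trace formulas for $G_2$ and
${\rm Sp}(4)$ \cite{FHW}, \cite{HW}. We derive the residues again in the
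form that we need. Combining Artin vanishing with duality and an Euler
characteristic is an idea of Danilov and Khovanskii \cite{DK}. Purity and
duality were applied to multiple Dirichlet series on the affine line in
\cite{DiP} and \cite{Sa}, and the Hurwitz spaces of the affine line are
related to local zeta functions in \cite{Ch}. The new results here are the
bounds in Propositions \ref{prop3} and \ref{prop5} and the formulas that
follow from them. We do not treat groups of higher rank, nor the singular
moduli space that occurs when $k=0$.

Section \ref{sec1} describes the critical sets, and Section \ref{sec2}
varies their stability condition. Sections \ref{sec3} and \ref{sec4} deal
with cubic and quadratic forms. The results are put together in Section
\ref{sec5}.

\section{The critical sets}\label{sec1}

Let $X$ be a compact connected Riemann surface of genus $g\geq 1$, and let
$D=p_1+\cdots+p_k$ be a reduced divisor on it. For a variety $Z$, put
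$$
[Z]\,=\,\sum_{i,l}(-1)^i\dim{\rm Gr}^W_lH^i_c(Z,{\mathbb Q})\,w^l\, ,
\qquad q\,=\,w^2\, .
$$
This extends to stacks of finite type with affine stabilizers, with values
in ${\mathbb Q}(w)$. For a smooth proper Deligne--Mumford stack it is
$\sum_ib_i(Z)(-w)^i$. After reduction modulo a large prime, $[Z]$ is
determined by the numbers of points over finite fields, counted with weight
$1/|{\rm Aut}|$. We use this to prove identities, and while counting we let
$q$ also denote the order of the field.

Let $S_d=[{\rm Sym}^dX]$, with $S_d=0$ for $d<0$, and let $P$ be the class
of the stack of line bundles of a given degree. Then
$$
P\,=\,\frac{(1-w)^{2g}}{q-1}\, ,\qquad
\zeta(z)\,:=\,\sum_dS_dz^d\,=\,\frac{(1-wz)^{2g}}{(1-z)(1-qz)}\, .
$$
We have $S_d=P(q^{d+1-g}-1)$ for $d>2g-2$, and
$\zeta(1/qz)=(qz^2)^{1-g}\zeta(z)$.

Let $G$ be ${\rm SO}(5,{\mathbb C})$ or $G_2$. Fix a maximal torus $T$,
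with cocharacter lattice $\Lambda$, roots $\Phi$ and Weyl group $W$. The
short simple root is $\alpha_1$ and the long one is $\alpha_2$. The Coxeter
number $h$ is $4$ or $6$ respectively. We identify $\Lambda_{\mathbb R}$
with its dual by an invariant inner product. Every root is a primitive
character of $T$, and the line orthogonal to a root contains a root.

Fix strictly dominant $\xi_1,\ldots,\xi_k\in\Lambda_{\mathbb Q}$ such that
\begin{equation}\label{gen}
0\,<\,\big|\alpha(\sigma_1\xi_1+\cdots+\sigma_k\xi_k)\big|\,<\,1
\qquad\text{for all }\alpha\in\Phi\text{ and }\sigma_i\in W\, .
\end{equation}
A \textit{parabolic Higgs $G$--bundle} is a holomorphic principal
$G$--bundle $E_G$, with a reduction to a Borel subgroup over each $p_i$,
and a section $\theta\in H^0(X,{\rm ad}(E_G)\otimes K_X(D))$ whose residues
lie in the nilradicals of these reductions.

A \textit{degree} is an element
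$\nu=(\mu,\sigma_1,\ldots,\sigma_k)\in\Lambda\times W^k$. In inner products
and in arguments of roots, $\nu$ stands for the vector
$\mu+\sum_i\sigma_i\xi_i$. A parabolic $T$--bundle of degree $\nu$ is a
$T$--bundle of degree $\mu$, where over $p_i$ we choose the Borel subgroup
whose roots are positive on $\sigma_i\xi_i$. Define
\begin{equation}\label{de}
d_\alpha(\nu)\,=\,\alpha(\mu)+2g-2+\#\{i\,:\,\alpha(\sigma_i\xi_i)>0\}\, ,
\qquad e_\alpha(\nu)\,=\,d_\alpha(\nu)+1-g\, .
\end{equation}
For such a bundle, the $\alpha$--component of the sheaf of Higgs fields is
a line bundle $L_\alpha$ of degree $d_\alpha$ and Euler characteristic
$e_\alpha$. The $\alpha$--component $L'_\alpha$ of the sheaf of
infinitesimal automorphisms is Serre dual to $L_{-\alpha}$, so
$\chi(L'_\alpha)=-e_{-\alpha}$. From \eqref{gen} we get
\begin{equation}\label{van}
\alpha(\nu)>0\ \Longrightarrow\ d_\alpha(\nu)>2g-2\ \Longrightarrow\
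H^1(X,L_\alpha)=0\, .
\end{equation}

For $\kappa\in\Lambda_{\mathbb R}$, let $G(\kappa)$ be the parabolic
subgroup whose roots are nonnegative on $\kappa$. A reduction to
$G(\kappa)$ has a parabolic degree $(\nu,\kappa)$, where $\nu$ is the
degree of any further reduction to a Borel subgroup. A parabolic Higgs
$G$--bundle is \textit{stable} if $(\nu,\kappa)<0$ for all $\kappa\neq0$
and all reductions to $G(\kappa)$ preserved by $\theta$. By \eqref{gen},
equality cannot occur for a maximal parabolic subgroup, so semistability is
the same as stability.

We use the following standard facts (see \cite{Fa}, \cite{Sm}, \cite{BR},
\cite{BGM}). The stable objects form a smooth Deligne--Mumford stack of
dimension $2N$, where
$$
N\,=\,(g-1)\dim G+kh\, ,
$$
and its coarse space $\mathcal M$ is quasiprojective. The action of
${\mathbb C}^*$ that scales $\theta$ has weight one on the symplectic form.
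The Hitchin map is proper. So the moment map of the circle action is a
proper Morse--Bott function, it is perfect over $\mathbb Q$, and its
critical set is the fixed point set \cite{Ki}, \cite{Hi}.

At a fixed point, the scaling of $\theta$ is compensated by a rational
one--parameter group of automorphisms of the parabolic bundle. This group
is unique, since a stable object has finitely many automorphisms. It gives
a dominant $\lambda\in\Lambda_{\mathbb Q}$ and a reduction $E_H$ to the
centralizer $H$ of $\lambda$, such that $\theta$ takes values in
$$
{\mathfrak g}_1\,=\,\bigoplus_{\beta\in\Phi_\lambda}{\mathfrak g}_\beta\, ,
\qquad\Phi_\lambda\,=\,\{\beta\in\Phi\,:\,\beta(\lambda)=1\}\, .
$$
Conversely, the Harder--Narasimhan reduction of such a pair $(E_H,\theta)$
is unique (\cite{DP}; see \cite{TW} for the passage to parabolic bundles),
so it is preserved by $\lambda$. Hence stability need only be tested on the
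reductions of $E_H$ to the subgroups $H\cap G(\kappa)$.

The center of $H$ must act on ${\mathfrak g}_1$ with finite kernel. Write
$\lambda$ as $(\alpha_1(\lambda),\alpha_2(\lambda))$. Inspection of the
positive roots leaves three cases.
\begin{enumerate}
\item $\lambda=0$. The critical set is the moduli space $\mathcal N$ of
stable parabolic $G$--bundles.

\item $\lambda=(1,1)$. Here $H=T$, and both components of $\theta$ are
nonzero. There is one critical set
${\rm Sym}^{d_{\alpha_1}}X\times{\rm Sym}^{d_{\alpha_2}}X$ for each degree
$\nu$ in the open cone spanned by $-\alpha_1$ and $-\alpha_2$.

\item $\lambda$ belongs to the set $\Sigma$ given in the following table.
\end{enumerate}
$$
\begin{array}{c|ccc|ccccc}
 & \multicolumn{3}{c|}{{\rm SO}(5,{\mathbb C})} & \multicolumn{5}{c}{G_2}\\
\hline
\lambda & (\frac12,0) & (1,0) & (0,1) &
(\frac12,0) & (0,\frac12) & (1,0) & (\frac13,0) & (0,1)\\
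\dim{\mathfrak g}_1 & 1 & 2 & 3 & 1 & 1 & 2 & 2 & 4
\end{array}
$$

\begin{lemma}\label{lem1}
We have $\sum_ib_i({\mathcal M})(-w)^{2N-i}=\sum_Fq^{\iota(F)}[F]$, where
$F$ runs over the connected critical sets, and
$\iota=\sum_{0<\alpha(\lambda)<1}e_\alpha$.
\end{lemma}

\begin{proof}
Let $m(F)$ be the dimension of the part of the tangent space on which
${\mathbb C}^*$ has positive weight. Perfection and Poincar\'e duality give
$\sum_ib_i({\mathcal M})(-w)^{4N-i}=\sum_Fq^{m(F)}[F]$. The symplectic form
pairs the weights $s$ and $1-s$. So $m(F)-N$ is half the number of weights
in the open interval $(0,1)$. The deformation complex has hypercohomology
in one degree only, so the multiplicities of the weights are Euler
characteristics. The sheaf $L_\alpha$ contributes $e_\alpha$ to the weight
$1-\alpha(\lambda)$, and $L'_{-\alpha}$ contributes $e_\alpha$ to the
weight $\alpha(\lambda)$. The lemma follows.
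\end{proof}

Let $\lambda\neq0$ be dominant and orthogonal to a simple root $\gamma$. A
\textit{class} $\tau$ is an equivalence class of degrees, where $\mu$ may
be changed by an element of $\Lambda\cap{\mathbb R}\gamma$ and any
$\sigma_i$ may be replaced by $s_\gamma\sigma_i$. The Borel reductions of a
parabolic $H$--bundle all have their degrees in one class. The number
$(\nu,\lambda)$ depends only on the class, and we denote it by
$(\tau,\lambda)$. The same holds for $\iota$.

Put $m_\gamma=2$ if $G={\rm SO}(5,{\mathbb C})$ and $\gamma=\alpha_1$, and
$m_\gamma=1$ otherwise; this is the number of topological types in a class.
By the recursion of \cite{AB}, the stack of stable parabolic $H$--bundles
of class $\tau$ has class $PB_\tau$, where
\begin{equation}\label{bt}
B_\tau\,=\,m_\gamma\,\zeta(q)(1+q)^k
-P\sum_{\nu\in\tau,\ \gamma(\nu)>0}q^{e_{-\gamma}(\nu)}\, .
\end{equation}
The same recursion for $G$ gives
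\begin{align}
[{\mathcal N}]\,=\;&|\pi_1(G)|\,\zeta(q)\zeta(q^{h-1})
\Big(\frac{(1+q)(q^h-1)}{q-1}\Big)^k
-P^2\sum_{\alpha_1(\nu),\,\alpha_2(\nu)>0}q^{\sum_{\alpha>0}e_{-\alpha}}
\label{bun}\\
&-P\sum_{\lambda=(1,0),(0,1)}\ \sum_{(\tau,\lambda)>0}
B_\tau\,q^{\sum_{\alpha(\lambda)>0}e_{-\alpha}}\, .\notag
\end{align}
The infinite sums in \eqref{bt} and \eqref{bun} are finite combinations of
geometric series in $q^{-1}$.

\section{Variation of the stability condition}\label{sec2}

Fix $\lambda\in\Sigma$, the simple root $\gamma$ orthogonal to it, and a
class $\tau$. In this section a \textit{pair} is a parabolic $H$--bundle of
class $\tau$ with a nonzero Higgs field $\theta$ taking values in
${\mathfrak g}_1$. The $H$--module ${\mathfrak g}_1$ is a space of binary
forms, of degree $\dim{\mathfrak g}_1-1$.

A reduction of $E_H$ to the Borel subgroup with root $\gamma$ is a section
of the associated ${\mathbb P}^1$--bundle. Its \textit{type} is
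$(\nu,\beta)$, where $\nu\in\tau$ is its degree and $\beta\in\Phi_\lambda$
is the lowest weight in which $\theta$ has a nonzero component. If the
section is generically a root of multiplicity $l\geq 0$ of the form
$\theta$, then
\begin{equation}\label{mult}
\beta(\gamma^\vee)\,=\,2l-(\dim{\mathfrak g}_1-1)\, .
\end{equation}
For $c\geq0$, a pair is called \textit{$c$--stable} if all its reductions
satisfy
\begin{equation}\label{cst}
\gamma(\nu)+c\,(\beta,\gamma)\,<\,0\, .
\end{equation}
We call $c$ \textit{generic} if the left side is nonzero for all
$\nu\in\tau$ and $\beta\in\Phi_\lambda$.

The cone of all $\kappa$ with $\gamma(\kappa)\geq0$ and
$\beta(\kappa)\geq0$ is spanned by $\lambda$ and
$\gamma-(\beta,\gamma)\lambda$. Therefore a pair defines a point of
$\mathcal M$ if and only if $(\tau,\lambda)<0$ and the pair is $c$--stable
for $c=-(\tau,\lambda)$. This value of $c$ is generic by \eqref{gen}, and
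so is $c=0$.

Let $R_\tau(c)$ be the class of the stack of $c$--stable pairs. Let
$R_\tau$ be the class of the stack of pairs that are $c$--stable for all
large $c$. Define
\begin{equation}\label{T}
T_\beta(\nu)\,=\,S_{d_\beta}\,
q^{\,e_{-\gamma}+\sum_{i\geq1}e_{\beta+i\gamma}}\, ,
\end{equation}
where the sum is over those $i$ for which $\beta+i\gamma$ is a root, and
put
\begin{equation}\label{W}
C_\tau(c)\,=\,P\sum_{(\beta,\gamma)>0}\
\sum_{\gamma(\nu)+c(\beta,\gamma)<0}T_\beta(\nu)
\ -\ P\sum_{(\beta,\gamma)<0}\
\sum_{\gamma(\nu)+c(\beta,\gamma)>0}T_\beta(\nu)\, .
\end{equation}
Here $\beta\in\Phi_\lambda$ and $\nu\in\tau$. The sums are finite, because
$T_\beta=0$ when $d_\beta<0$.

\begin{proposition}\label{prop1}
If $c\geq\max\{0,-(\tau,\lambda)\}$ is generic, then
$R_\tau(c)=R_\tau+C_\tau(c)$.
\end{proposition}

\begin{proof}
Take two different reductions of one pair, of types $(\nu,\beta)$ and
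$(\nu',\beta')$. They are generically transverse, so
$\gamma(\nu)+\gamma(\nu')\leq0$. By \eqref{mult} we also have
$(\beta,\gamma)+(\beta',\gamma)\leq0$. Hence at most one reduction violates
\eqref{cst}. So the characteristic function of the $c$--stable pairs is $1$
minus the number of reductions that violate \eqref{cst}.

For a given pair, $\gamma(\nu)$ is bounded above. So, as $c$ tends to
infinity, the reductions with $(\beta,\gamma)>0$ come to violate
\eqref{cst}, and those with $(\beta,\gamma)<0$ cease to do so. It remains
to show that, for $(\nu,\beta)$ occurring in \eqref{W}, the stack of pairs
equipped with a reduction of type $(\nu,\beta)$ has class $PT_\beta(\nu)$.

Since $\beta$ is primitive, the $T$--bundle and the nonzero section
$\theta_\beta$ of $L_\beta$ contribute $PS_{d_\beta}$. The extension class
of the bundle and the component $\theta_{\beta+\gamma}$ are governed by the
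complex
$$
{\rm ad}(\theta_\beta)\,:\,L'_\gamma\,\longrightarrow\,L_{\beta+\gamma}\, ,
$$
where the target is zero if $\beta+\gamma$ is not a root. The cokernel is a
torsion sheaf, so there is no second hypercohomology. These data therefore
contribute $q^{e_{-\gamma}+e_{\beta+\gamma}}$.

For the remaining components, write $\nu=s\lambda-c'\beta$. The inequality
in \eqref{W} says that $c'>c$, and so
$s(\lambda,\lambda)=c'+(\tau,\lambda)>0$. If $i\geq2$ and $\beta+i\gamma$
is a root, then $(\beta,\beta+i\gamma)\leq0$, because $i\gamma$ is not a
root. Hence $(\beta+i\gamma)(\nu)\geq s>0$. By \eqref{van}, the component
$\theta_{\beta+i\gamma}$ is unobstructed, and it contributes
$q^{e_{\beta+i\gamma}}$.
\end{proof}

We now describe $R_\tau$. Put
$j_i=\#\{\beta\in\Phi_\lambda\,:\,\beta(\sigma_i\xi_i)<0\}$. The condition
on the residue says that the form $\theta(p_i)$ vanishes to order at least
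$j_i$ at the point $\ell_i\in{\mathbb P}^1$ given by the parabolic
structure. From \eqref{mult} we get the following.
\begin{enumerate}
\item If $\Phi_\lambda=\{\beta\}$, the pair is stable exactly when the
parabolic $H$--bundle is. So $R_\tau=B_\tau S_{d_\beta}$.

\item If $\dim{\mathfrak g}_1=2$, the root of $\theta$ violates \eqref{cst}
for large $c$. So $R_\tau=0$.

\item If $\dim{\mathfrak g}_1=3$, then $H={\rm PGL}(2)\times{\mathbb C}^*$.
The field $\theta$ is a traceless endomorphism with values in a line bundle
of degree
\begin{equation}\label{n3}
n\,=\,(\alpha_1+\alpha_2)(\mu)+2g-2+k\, .
\end{equation}
The pairs counted by $R_\tau$ are those for which $\det\theta\neq0$, and
$\gamma(\nu)<0$ for every $\theta$--invariant reduction.

\item If $\dim{\mathfrak g}_1=4$, then $H={\rm GL}(2)$ and
${\mathfrak g}_1={\rm Sym}^3\otimes\det^{-1}$. After a twist by $K_X(D)$,
the rank two bundle has degree
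\begin{equation}\label{n4}
n\,=\,(3\alpha_1+2\alpha_2)(\mu)+2(2g-2+k)\, .
\end{equation}
The pairs counted by $R_\tau$ are those with nonzero discriminant.
\end{enumerate}

\section{Binary cubic forms}\label{sec3}

For ${\bf j}=(j_1,\ldots,j_k)$, let $Q^{\bf j}_n$ be the stack of the
following data: a rank two bundle $V$ of degree $n$, a form
$f\in H^0(X,{\rm Sym}^3V\otimes\det V^{-1})$ with nonzero discriminant
$\Delta\in H^0(X,(\det V)^2)$, and points $\ell_i$ at which the $f(p_i)$
vanish to order at least $j_i$. So $R_\tau=[Q^{\bf j}_n]$ in case (4)
above. Put
$$
Z^{\bf j}(z)\,=\,\sum_n[Q^{\bf j}_n]z^n\, .
$$
A point with $j_i=0$ merely multiplies the series by $1+q$, and a point
with $j_i=4$ multiplies it by $(1+q)z^2$. So we assume that
$j_i\in\{1,2,3\}$, and we allow $k=0$. Put $r=\sum_i(j_i-1)$.

\begin{lemma}\label{lem2}
The stack $Q^{\bf j}_n$ is a smooth proper Deligne--Mumford stack of pure
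dimension $2n-r$. Restriction of the data to a finite subscheme of $X$ is a
smooth morphism. The map $Q^{\bf j}_n\to{\rm Sym}^{2n-r}X$ given by
${\rm div}(\Delta)-\sum(j_i-1)p_i$ is semismall.
\end{lemma}

\begin{proof}
The forms with nonzero discriminant are one orbit of ${\rm GL}(2)$, with
stabilizer the symmetric group ${\mathfrak S}_3$. So the deformation
complex is an injection of vector bundles, whose cokernel is a torsion
sheaf of length $2n-r$. Neither this complex nor its twist by a divisor has
second hypercohomology. This proves the statements on smoothness and
dimension.

By the Delone--Faddeev correspondence, $(V,f)$ is the same as a generically
\'etale ${\mathcal O}_X$--algebra that is locally free of rank three. Those
of given discriminant degree form a bounded family. Take such an algebra
over the fraction field of a discrete valuation ring. By Abhyankar's lemma,
after a finite base change it has a unique \'etale extension over the
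generic point of the special fiber. It then extends uniquely over the
remaining finite set, because a reflexive sheaf on a regular surface is
locally free. This proves properness.

The orders in an \'etale cubic algebra over a local field, counted by
colength in the maximal order, have the generating series
\begin{equation}\label{ord}
\frac{\prod_l(1+z^{f_l})}{(1-z^2)(1-qz^3)}\, ,
\end{equation}
where the $f_l$ are the residue degrees \cite{DW}. So an unmarked zero of
$\Delta$ of order $\delta$ contributes at most $\lfloor\delta/6\rfloor$ to
the dimension of the fiber, while it contributes $\delta-1$ to the
codimension of the stratum. The point $p_i$ contributes $\delta-j_i+1$ to
the codimension. It contributes at most $\lfloor\delta/6\rfloor$ to the
fiber where $f(p_i)\neq0$, and at most $1+\lfloor(\delta-4)/6\rfloor$ where
$f(p_i)=0$. In each case twice the dimension is at most the codimension.
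\end{proof}

Put $s_1=2$, $s_2=1+q$ and $s_3=2q$.

\begin{proposition}\label{prop2}
The series $(1-z)(1-q^2z)(1-qz^3)(1-q^5z^3)Z^{\bf j}(z)$ is a polynomial,
and
\begin{align*}
(1-z)Z^{\bf j}\big|_{z=1}\,&=\,
-P\zeta(q)\Big((1+q)^k+\prod_is_{j_i}\Big)\, ,\\
(1-qz^3)Z^{\bf j}\big|_{qz^3=1}\,&=\,-Pq^{g-1}\zeta(z^2)(1+qz^2)^k\, .
\end{align*}
\end{proposition}

\begin{proof}
We compute $[Q^{\bf j}_n]$ for large $n$ from Proposition \ref{prop1} with
$c=0$. In this proof we allow $j_i=0$, so we may assume that $k\geq1$. Take
$G=G_2$, $\lambda=(0,1)$ and $\gamma=\alpha_1$. Every $(n,{\bf j})$ comes
from some class $\tau$. Put $\beta_l=(3-l)\alpha_1+\alpha_2$ for
$0\leq l\leq3$, and write $d_l$, $e_l$, $T_l$ for $d_{\beta_l}$,
$e_{\beta_l}$, $T_{\beta_l}$. The sum $e=e_0+\cdots+e_3$ is constant on
$\tau$, and $e-2n$ does not depend on $n$. For large $n$, the Higgs fields
on any stable parabolic $H$--bundle form a space of dimension $e$. So
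$$
[Q^{\bf j}_n]\,=\,PB_\tau(q^e-1)-C_\tau(0)\, .
$$

The class $\tau$ is a union of $2^k$ copies of $\mathbb Z$. Near each end,
the functions summed below are combinations of geometric progressions with
ratios different from $1$. We sum them as rational functions. With this
convention, a geometric progression has sum zero over $\mathbb Z$.

Put $E_l=q^{e_{-\gamma}+e_0+\cdots+e_{l-1}}$, so that
$T_l=P(E_{l+1}-E_l)$ whenever $d_l>2g-2$. For large $n$ this applies to
$l=0,1$ if $\gamma(\nu)>0$, and to $l=2,3$ if $\gamma(\nu)<0$. We have
$E_4=q^eE_0$ and $\sum_\tau E_0=\sum_\tau E_2=0$. Therefore
\begin{align*}
P\sum_{\nu\in\tau}(T_0+T_1-T_2-T_3)-C_\tau(0)
\,&=\,P^2\sum_{\gamma(\nu)>0}(E_2-E_0)-P^2\sum_{\gamma(\nu)<0}(E_4-E_2)\\
&=\,P^2(q^e-1)\sum_{\gamma(\nu)>0}E_0\, .
\end{align*}
Together with \eqref{bt}, this gives
\begin{equation}\label{big}
[Q^{\bf j}_n]\,=\,P\zeta(q)(1+q)^k(q^e-1)
-P\sum_{\nu\in\tau}(T_0+T_1-T_2-T_3)\, .
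\end{equation}

The copies of $\mathbb Z$ are indexed by the sets
$I=\{i:\gamma(\sigma_i\xi_i)<0\}$. The $\beta_l$ that are negative on
$\sigma_i\xi_i$ are the first $j_i$ of them if $i\in I$, and the last $j_i$
of them otherwise. So \eqref{de} and \eqref{n4} give
\begin{align*}
e_{-\gamma}+e_0\,&=\,d_1+\#\{i\notin I:j_i=3\}+\#\{i\in I:j_i\neq1\}\, ,\\
n\,&=\,2d_0+2\,\#\{i\in I:j_i\neq0\}+3(e_{-\gamma}-g+1-|I|)\, .
\end{align*}
On each copy, $d_1$ runs over $\mathbb Z$, and $d_0$ runs over a residue
class modulo $3$. Put $s_0=1+q$. Then
$$
\sum_\tau T_1=\zeta(q)\prod_is_{j_i}\, ,\qquad
\sum_\tau T_0=\frac{q^{g-1}}{3}\sum_{qz^3=1}z^{-n}\zeta(z^2)
\prod_{j_i=0}(1+q)\prod_{j_i\neq0}(1+qz^2)\, .
$$
The exponents of $q$ in $T_2$ and $T_3$ are $2n-2d_2$ and $(5n-d_3)/3$, up
to constants depending on $I$. So their sums are combinations of the
functions $z^{-n}$ with $q^2z=1$ or $q^5z^3=1$. The proposition now follows
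from \eqref{big}.
\end{proof}

From now on we put $z=t^2/w^2$, and regard $w^rZ^{\bf j}$ as a rational
function of $w$ over ${\mathbb Q}(t)$. By Lemma \ref{lem2} and Poincar\'e
duality, it is invariant under $w\mapsto1/w$.

We say that a rational function is \textit{regular} if it has no pole at
$w=0$. A rational function is regular if the coefficients of its power
series in the other variables are polynomials in $w$. Indeed, if $w$
divided its denominator, then $w$ would divide its numerator too.

\begin{lemma}\label{lem3}
Let $U$ be a smooth Deligne--Mumford stack of pure dimension $d$, with a
proper semismall map to an affine variety. Suppose that $U$ has
\emph{defect} at most $a$, meaning that $H^i_c(U)$ has weights at least
$i-a$ for all $i$. Then $w^{a-d}[U]\in{\mathbb Z}[w]$. The same holds with
coefficients in a local system with finite monodromy.
\end{lemma}

\begin{proof}
The direct image of the coefficient sheaf, shifted by $d$, is perverse. So
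$H^i_c(U)=0$ for $i<d$ by Artin vanishing \cite[4.1]{BBD}.
\end{proof}

Note that the complement of $a$ smooth transverse divisors in a smooth
proper stack has defect at most $a$.

\begin{proposition}\label{prop3}
The function $w^rZ^{\bf j}$ is regular.
\end{proposition}

\begin{proof}
Choose a point $p$ outside $D$, with local parameter $\varpi$. Let
$A=Z^{\bf j}$. For $l=1,2,3$, let $A_l$ be the series of the stacks
$Q^{{\bf j},l}$ that have an additional root $\ell$ of multiplicity at
least $l$ over $p$. Consider the four open substacks
\begin{align*}
U_0&=\{\Delta(p)\neq0\}\subset Q^{\bf j}\, ,&
U_1&=\{\Delta(p)\neq0\}\subset Q^{{\bf j},1}\, ,\\
U_2&=\{{\rm ord}_p\Delta=1\}\subset Q^{{\bf j},2}\, ,&
U_3&=\{{\rm ord}_p\Delta=2\}\subset Q^{{\bf j},3}\, .
\end{align*}
We use the same letters for their series. By Lemma \ref{lem2}, each of them
has, in each degree, a proper semismall map to a symmetric product of the
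affine curve $X\setminus\{p\}$. We claim that each has defect at most $2$,
and that
\begin{equation}\label{rel}
\begin{aligned}
U_0&=(1+qz^2)A-A_2\, ,& U_2&=(1+z)A_2-zA_1-A_3\, ,\\
U_1&=A_1-2A_2+A_3\, ,\quad& U_3&=A_3-zA_2-(1+q)z^2A+z^2A_1\, .
\end{aligned}
\end{equation}

For a binary cubic form over a finite field, let $\rho_l$ be the number of
its rational roots of multiplicity at least $l$; for the zero form this is
$q+1$. Checking each type of form, we find that
$$
{\bf 1}_{\Delta\neq0}\,=\,1-\rho_2+q\,{\bf 1}_0\, ,\qquad
\rho_1{\bf 1}_{\Delta\neq0}\,=\,\rho_1-2\rho_2+\rho_3\, .
$$
This gives the formulas for $U_0$ and $U_1$. The forms with a marked root
of multiplicity at least $l$ make up a smooth variety of dimension $5-l$,
which is proper and semismall over its image. So, up to sign, the functions
$1$, $\rho_1$, $\rho_2$, $\rho_3$, $q{\bf 1}_0$ are the trace functions of
pure perverse sheaves of weights $4$, $4$, $3$, $2$, $2$. The two left hand
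sides are the trace functions of perverse sheaves, because the inclusion of
$\{\Delta\neq0\}$ is affine. Trace functions determine composition factors.
Hence the composition factors of these two sheaves have weights at least
$2$. We pull them back by the smooth map of restriction to $p$. Since
$Q^{\bf j}_n$ is proper, each factor has pure cohomology
\cite[5.1]{BBD}. So $U_0$ and $U_1$ have defect at most $4-2=2$.

Next, write $f=a_0x_1^3+a_1x_1^2x_2+a_2x_1x_2^2+a_3x_2^3$ near $p$, with
$\ell=[1:0]$. On $Q^{{\bf j},2}$ we have $\Delta\equiv-4a_0a_2^3$ modulo
$\varpi^2$. On $Q^{{\bf j},3}$ we have $\Delta\equiv-27a_0^2a_3^2$ modulo
$\varpi^3$. So for $l=2,3$, the stack $U_l$ is the complement of the two
divisors $\{\varpi^2\mid a_0\}$ and $\{\varpi\mid a_l\}$. These are smooth
and transverse by Lemma \ref{lem2}, so the defect is at most $2$. The
second divisor is $Q^{{\bf j},l+1}_n$. The Hecke modification
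$$
(a_0,a_1,a_2,a_3)\,\longmapsto\,
(\varpi^{-2}a_0,\ \varpi^{-1}a_1,\ a_2,\ \varpi a_3)
$$
identifies the first divisor with $Q^{{\bf j},l-1}_{n-1}$, and the
intersection with $Q^{{\bf j},l}_{n-1}$. This proves the claim.

Put $A'=w^rA$ and $A'_l=w^{r+l-1}A_l$. By Lemma \ref{lem3}, the following
four rational functions are regular:
\begin{align*}
w^{r+2}U_0\,&=\,(w^2+t^4)A'-wA'_2\, ,\\
w^{r+2}U_1\,&=\,w^2A'_1-2wA'_2+A'_3\, ,\\
w^{r+3}U_2\,&=\,(w^2+t^2)A'_2-wt^2A'_1-wA'_3\, ,\\
w^{r+4}U_3\,&=\,w^2A'_3-wt^2A'_2-(1+w^2)t^4A'+t^4A'_1\, .
\end{align*}
At $w=0$, these linear forms in $A',A'_1,A'_2,A'_3$ become $t^4A'$, $A'_3$,
$t^2A'_2$ and $t^4(A'_1-A')$, which are linearly independent. So the
inverse of the matrix of the system has regular entries. Hence $A'$ is
regular.
\end{proof}

Let $E^{\bf j}(t)=\sum(d\,G_0)^{2g-2}f_{j_1}\cdots f_{j_k}$, where the sum
has eight terms. They are the five rows of the following table, and the
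first three rows again with $t$ replaced by $-t$.
$$
\begin{array}{c|c|c|c|c}
d & G_0 & f_1 & f_2 & f_3\\ \hline
6 & (1-t)^2(1-t+t^2) & 3-3t+2t^2 & 3t-4t^2+3t^3 & 2t^2-3t^3+3t^4\\
2 & (1-t)(1-t^3) & 1+t & t+t^3 & t^3+t^4\\
3 & 1+t^2+t^4 & -t^2 & -t^2 & -t^2\\
3 & (1-t^2)^2 & 3-t^2 & 2t^2 & 3t^4-t^2\\
3 & (1-t^2)^2 & 2t^2 & 2t^2 & 2t^2
\end{array}
$$

\begin{lemma}\label{lem4}
The value of $Z^{\bf j}$ at $w=1$ is $E^{\bf j}(t)$.
\end{lemma}

\begin{proof}
This value is the series of Euler characteristics of the coarse spaces. A
point of $Q^{\bf j}$ consists of a branched $\Gamma$--cover of $X$, where
$\Gamma={\mathfrak S}_3$, together with local data. These are an order at
each point of $X$, and a root $\ell_i$ over each $p_i$.

For commuting $\sigma,\rho\in\Gamma$, consider the variety of local data
with monodromy $\sigma$ and with ${\rm ord}\,\Delta=\delta$. Let
$F(\sigma,\rho)$ be the sum over $\delta$ of $t^\delta$ times the Lefschetz
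number of $\rho$ on this variety. For an irreducible character $\psi$ of
the centralizer $\Gamma_\rho$, put
$F_{\rho,\psi}=\sum_{\sigma\in\Gamma_\rho}F(\sigma,\rho)\psi(\sigma)/\psi(1)$.
Define $F^{(l)}_{\rho,\psi}$ in the same way at a marked point with
$j_i=l$. Then
\begin{equation}\label{frob}
Z^{\bf j}\big|_{w=1}\,=\,\sum_{[\rho]}\sum_\psi
\Big(\frac{|\Gamma_\rho|}{\psi(1)}\Big)^{2g-2}
F_{\rho,\psi}^{\,2-2g-k}\prod_iF^{(j_i)}_{\rho,\psi}\, ,
\end{equation}
where $[\rho]$ runs over the conjugacy classes. To see this, first fix the
divisor of $\Delta$. The Euler characteristic of a quotient by $\Gamma$ is
the average of the Lefschetz numbers. The covers fixed by $\rho$ are those
with monodromy in $\Gamma_\rho$, and Frobenius' formula counts them. This
gives a sum over $(\rho,\psi)$ of
$(|\Gamma_\rho|/\psi(1))^{2g-2}$ times a product of local terms.
Integrating the product over all divisors, with respect to the Euler
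characteristic, raises $F_{\rho,\psi}$ to the power $\chi(X\setminus D)$.

The point counts \eqref{ord} are polynomials in $q$. So we obtain the
Lefschetz numbers by taking the algebra with inertia $\sigma$ and Frobenius
$\rho$, and setting $q=1$. Thus
$$
F(\sigma,\rho)\,=\,
\frac{t^{3-o(\sigma)}\prod_O(1+t^{2|O|})}{(1-t^4)(1-t^6)}\, ,
$$
where $o(\sigma)$ is the number of cycles of $\sigma$, and $O$ runs over
the orbits of $\rho$ on these cycles. This gives
$d=|\Gamma_\rho|/\psi(1)$ and $G_0=1/F_{\rho,\psi}$ as in the table. The
rows correspond, in order, to $\rho=1$ with $\psi$ linear; $\rho$ of order
two; $\rho$ of order three with $\psi\neq1$; $\rho=1$ with $\psi(1)=2$; and
$\rho$ of order three with $\psi=1$.

The relations \eqref{rel} also hold for the local series. So the ratios
$f_l=F^{(l)}_{\rho,\psi}/F_{\rho,\psi}$ satisfy
$$
1+t^4-f_2=G_0\, ,\quad f_1-2f_2+f_3=aG_0\, ,\quad
(1+t^2)f_2-t^2f_1-f_3=btG_0\, .
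$$
Here $a$ is the number of fixed points of the permutation $\rho$, and $b$
is the sum of $\psi(\sigma)/\psi(1)$ over the transpositions in
$\Gamma_\rho$. Solving these equations gives the last three columns.
\end{proof}

We state the next lemma with a second variable $u$, which is needed in
Section \ref{sec4}.

\begin{lemma}\label{lem5}
Let $\phi\in{\mathbb Q}(t,u)(w)$ be regular and invariant under
$w\mapsto1/w$. Suppose that its poles are simple and lie among distinct
elements $v_1^{\pm1},\ldots,v_m^{\pm1}$ of the algebraic closure of
${\mathbb Q}(t,u)$. Then
$$
\phi(w)\,=\,\phi(1)+\sum_lc_l\,{\mathcal K}(w,v_l)\, ,\qquad
c_l\,=\,(1-v_l/w)\phi\big|_{w=v_l}\, .
$$
\end{lemma}

\begin{proof}
The difference of the two sides is invariant under $w\mapsto1/w$, and it
has no pole at $0$ or at any $v_l$. So it is constant in $w$. It vanishes
at $w=1$.
\end{proof}

For a rational function $c(w,z,y)$ and a monomial $M$ in $t$ and $u$,
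define
\begin{equation}\label{br}
\big\langle c\ \big|\ w^m=M\big\rangle\,=\,\frac1m\sum_{v^m=M}
v^r\,c\big(v,\,t^2/v^2,\,u/v\big)\,{\mathcal K}(w,v)\, .
\end{equation}
The substitution of $v$ for $w$ applies also inside $q$, $P$, $\zeta$ and
$s_l$.

\begin{theorem}\label{thm1}
For ${\bf j}\in\{1,2,3\}^k$, with $k\geq0$,
\begin{align*}
w^rZ^{\bf j}(t^2/w^2)\,=\,E^{\bf j}(t)
&-\Big\langle P\zeta(q)\Big((1+q)^k+\prod_is_{j_i}\Big)\ \Big|\
w^2=t^2\Big\rangle\\
&-\Big\langle Pq^{g-1}\zeta(z^2)(1+qz^2)^k\ \Big|\ w^4=t^6\Big\rangle\, .
\end{align*}
\end{theorem}

\begin{proof}
We have $1-z=1-t^2/w^2$ and $1-qz^3=1-t^6/w^4$. The other two factors in
Proposition \ref{prop2} are the images of these under $w\mapsto1/w$. By
Proposition \ref{prop3} we may apply Lemma \ref{lem5}. The coefficients are
given by Proposition \ref{prop2} and Lemma \ref{lem4}.
\end{proof}

Theorem \ref{hur} is the case $k=0$, with $v$ replaced by $v^3$ in the last
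sum.

\section{Binary quadratic forms}\label{sec4}

A nondegenerate binary quadratic form has an infinite stabilizer, so we
rigidify it by adding a section. Let ${\mathcal H}^{\bf j}_{n,m}$ be the
stack of the following data: a line bundle $L$ of degree $n$, a rank two
bundle $V$ of degree $m-n$, a traceless map $\theta:V\to V\otimes L$, a
section $v$ of $V$, and lines $\ell_i\subset V_{p_i}$. We require that
$s=-\det\theta$ and $v\wedge\theta v$ be nonzero, and that the quadratic
form $x\mapsto x\wedge\theta(p_i)x$ vanish to order at least $j_i$ at
$\ell_i$. Put
$$
H^{\bf j}(z,y)\,=\,\sum_nH^{\bf j}_n(y)z^n\,=\,
\sum_{n,m}[{\mathcal H}^{\bf j}_{n,m}]z^ny^m\, ,\qquad
{\mathcal L}^{\bf j}\,=\,H^{\bf j}/\zeta(y)\, .
$$
A point with $j_i=0$ multiplies the series by $1+q$, and a point with
$j_i=3$ multiplies it by $(1+q)zy$. So until Proposition \ref{prop6} we
assume that $j_i\in\{1,2\}$, and we allow $k=0$. Again $r=\sum_i(j_i-1)$.

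The pair $(L,s)$ defines a reduced double cover $Y\to X$. The data
$(V,\theta,v)$ amount to a torsion free sheaf of rank one on $Y$ with a
generically generating section. Since $Y$ is Gorenstein, dualizing turns
this into an ideal of colength $m$. So for $k=0$ our stack is the relative
Hilbert scheme of these covers, and in general it is proper. The generic
stabilizer is now of order two. As in Lemma \ref{lem2}, it follows that
${\mathcal H}^{\bf j}_{n,m}$ is a smooth Deligne--Mumford stack of
dimension $2n+m-r$, and that restriction to finite subschemes is smooth.

Suppose that $s$ vanishes to order $\delta$ at a rational point, and put
$c=\lfloor\delta/2\rfloor$. Let $\chi$ be $1$, $-1$ or $0$ according as the
normalization of $Y$ is split, inert or ramified there. The ideals
cosupported over this point have the classical generating series (see
\cite{Za})
\begin{equation}\label{zag}
\frac{\sum_{i=0}^c(qy^2)^i-\chi y\sum_{i=0}^{c-1}(qy^2)^i}
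{(1-y)(1-\chi y)}\, .
\end{equation}
Let ${\mathcal L}_Y(y)$ be the series of all ideals of finite colength on
$Y$, divided by $\zeta(y)$. By \eqref{zag}, it is a quadratic $L$--function
times a polynomial, and it satisfies
\begin{equation}\label{fe}
{\mathcal L}_Y(y)\,=\,(qy^2)^{n+g-1}{\mathcal L}_Y(1/qy)\, .
\end{equation}
It is a polynomial unless $Y$ is geometrically reducible, in which case the
$L$--function is $\zeta(y)$ or $\zeta(-y)$.

The divisors of $s$ and $v\wedge\theta v$ give a map
${\mathcal H}^{\bf j}_{n,m}\to{\rm Sym}^{2n-r}X\times{\rm Sym}^mX$, and
this map is semismall. Indeed, let the two sections vanish to orders
$\delta$ and $\delta'$ at a point. The point contributes $\delta+\delta'-1$
to the codimension if it is unmarked, and $\delta+\delta'-j_i+1$ if it is
$p_i$. By \eqref{zag}, it contributes at most $\min(\delta,\delta')/2$ to
the dimension of the fiber. The only exception is the locus
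$\theta(p_i)=0$, where $\delta'\geq1$ and the bound is $1+(\delta-2)/2$.

\begin{proposition}\label{prop4}
The product of ${\mathcal L}^{\bf j}$ with
$$
(1-z)(1-q^2z)(1-qzy^2)(1-q^3zy^2)(1-y^2)(1-q^2y^2)
$$
is a polynomial, and
\begin{align*}
(1-z){\mathcal L}^{\bf j}\big|_{z=1}\,&=\,-P\zeta(qy^2)(1+qzy)^k\, ,\\
(1-qzy^2){\mathcal L}^{\bf j}\big|_{qzy^2=1}\,&=\,
-Py^{2-2g}\zeta(y^2)(1+qzy)^k\, ,\\
(1-y^2){\mathcal L}^{\bf j}\big|_{y^2=1}\,&=\,-P\zeta(qz)(1+y)^k(qz)^r\, .
\end{align*}
\end{proposition}

\begin{proof}
Let $\chi_i\in\{0,\pm1\}$ be the quadratic residue symbol of $s(p_i)$. The
number of choices of $\ell_i$ is $1+\chi_i$ if $j_i=1$, and $1-\chi_i^2$ if
$j_i=2$, with $q$ more choices when $\theta(p_i)=0$. Imposing
$\theta(p_i)=0$ multiplies a series by $zy$. Hence
\begin{equation}\label{exp}
{\mathcal L}^{\bf j}\,=\,\sum_{(L,s)}z^n{\mathcal L}_Y(y)
\prod_{j_i=1}(1+qzy+\chi_i)\prod_{j_i=2}(1+qzy-\chi_i^2)\, ,
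\end{equation}
where each $(L,s)$ is counted with weight $1/2$. For a monomial $\omega$ in
the $\chi_i$, let ${\mathcal L}^\omega_n$ be the weighted sum of
$\omega{\mathcal L}_Y$ over the pairs $(L,s)$ with $\deg L=n$.

An ideal on $Y$ is given by two effective divisors $D_1,D_2$ on $X$, and a
section $a$ of $L|_{D_1}$ with $a^2=s|_{D_1}$. Its colength is
$\deg D_1+2\deg D_2$. If $\deg D_1<2n-2g+2-k$, the sections
$s\in H^0(X,L^2)$ are equidistributed modulo $D_1+D$. We sum over all $s$,
and then subtract the term $s=0$. For that term, the number of $a$ with
$a^2=0$ has the generating series $\zeta(y)\zeta(qy^2)/\zeta(y^2)$. We find
that, modulo $y^{2n-2g+2-k}$, the series ${\mathcal L}^\omega_n$ agrees
with
$$
F_n(y)\,=\,Pq^{2n+1-g}\zeta(y^2)\pi_\omega(y)-\epsilon_\omega P\zeta(qy^2)\, .
$$
Here $\pi_\omega$ is a polynomial independent of $n$, and $\epsilon_\omega$
is $1$ for $\omega=1$ and $0$ otherwise.

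Put $F_n^*(y)=(qy^2)^{n+g-1}F_n(1/qy)$. The rational function
${\mathcal L}^\omega_n-F_n-F_n^*$ vanishes to order $2n-O(1)$ at $y=0$. It
satisfies \eqref{fe}, so its pole at infinity has bounded order. Its
denominator is bounded too. Hence it is zero for large $n$. Summing
$(F_n+F_n^*)z^n$ gives the denominator in the proposition. The poles at
$z=1$ and $qzy^2=1$ come only from $\omega=1$, and this gives the first two
residues.

The pole at $y=1$ comes from the covers with $s=\vartheta^2$, where
$\vartheta\in H^0(X,L)$. For these, the product of the numerators in
\eqref{zag} is $q^n$ at $y=1$. For $\omega=1$ they contribute
$-P\zeta(qz)$. The pole at $y=-1$ comes in the same way from their constant
quadratic twists. In both cases $\chi_i=y$ if $\vartheta(p_i)\neq0$, and
$\chi_i=0$ otherwise. The condition $\vartheta(p_i)\neq0$ multiplies
$\zeta(qz)$ by $1-qz$. So the factors in \eqref{exp} become $1+y$ and
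$qz(1+y)$.
\end{proof}

Put $z=t^2/w^2$ and $y=u/w$. Both $w^rH^{\bf j}$ and $\zeta(y)$ are
invariant under $w\mapsto1/w$, and hence so is $w^r{\mathcal L}^{\bf j}$.

\begin{proposition}\label{prop5}
The function $w^r{\mathcal L}^{\bf j}$ is regular.
\end{proposition}

\begin{proof}
Since $\zeta(u/w)$ vanishes at $w=0$, it is not enough to show that
$w^rH^{\bf j}$ is regular. We remove the factor $\zeta$ by a twist. Choose
a point $p$ outside $D$, and a geometrically connected \'etale double cover
of $X$, with character $\eta$. We enlarge the finite field so that the
cover splits over $p$ and over every $p_i$. The character $\eta$ defines a
local system on ${\rm Sym}^mX$, and hence on our stacks. In this proof all
cohomology is taken with these coefficients.

Let $A$ be the twisted series of ${\mathcal H}^{\bf j}$. Let $A_1$ and
$A_2$ be those of the stacks ${\mathcal H}^{{\bf j},1}$ and
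${\mathcal H}^{{\bf j},2}$ that have an additional line $\ell$ over $p$.
After removal of the factor $1/(1-y)$, the expression \eqref{zag} depends
only on $y^2$ and $\chi y$. So twisting the coefficients of
${\mathcal L}_Y$ by $\eta$ has the same effect as twisting the cover $Y$ by
$\eta$. The latter operation permutes the pairs $(L,s)$, and it changes
nothing over the marked points. The $L$--function of $\eta$ has class
$(1-wy)^{2g-2}$. Therefore
$$
A\,=\,(1-u)^{2g-2}{\mathcal L}^{\bf j}\, ,\qquad
A_l\,=\,(1-u)^{2g-2}{\mathcal L}^{{\bf j},l}\, .
$$
It suffices to prove that $w^rA$ is regular.

Let $U_0\subset{\mathcal H}^{\bf j}$ and
$U_1\subset{\mathcal H}^{{\bf j},1}$ be the loci $s(p)\neq0$, and let
$U_2\subset{\mathcal H}^{{\bf j},2}$ be the locus ${\rm ord}_p\,s=1$. Then
\begin{equation}\label{rel2}
\begin{gathered}
U_0\,=\,(1+qzy)A-A_2\, ,\qquad U_1\,=\,A_1-A_2\, ,\\
U_2\,=\,A_2-z(1+y)(1+qy)A+zyA_1\, .
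\end{gathered}
\end{equation}
The first two formulas follow by counting lines, as in \eqref{exp}. For the
third, write
$\theta=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ in a
local frame $x_1,x_2$ with $x_1(p)\in\ell$. On
${\mathcal H}^{{\bf j},2}$, the parameter $\varpi$ divides $a$ and $c$. So
$U_2$ is the complement of the smooth transverse divisors
$\{\varpi\mid b\}$ and $\{\varpi^2\mid c\}$. The first has series
$(1+q)zyA$, and their intersection has series $zyA_1$. On the second,
$\theta$ is divisible by $\varpi$ on the larger bundle with frame
$\varpi^{-1}x_1,x_2$. The bundle $V$ is recovered from the larger one by
choosing a line over $p$ that contains $v(p)$. So the second divisor has
series $z(1+qy^2)A$. This proves \eqref{rel2}.

The stack $U_1$ has defect at most $1$, and $U_2$ has defect at most $2$.
Let $U_l^\circ\subset U_l$ be the locus where $(v\wedge\theta v)(p)\neq0$,
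which means that the subscheme of $Y$ has no point over $p$. In each
degree, $U_l^\circ$ is proper and semismall over an affine variety.

On $U_1$, the curve $Y$ has two labeled smooth points over $p$. The locus
where the subscheme contains a given one of them is a copy of $U_1$ with
$m$ lowered by one. The locus where it contains both is a copy with $m$
lowered by two. By the long exact sequences, $U_1^\circ$ has defect at most
$3$. The same holds for its quotient $U_0^\circ$ by the involution that
exchanges the labels. On $U_2$ there is one smooth point over $p$, so
$U_2^\circ$ also has defect at most $3$. The three series are
$$
U_1^\circ=(1-y)^2U_1\, ,\qquad U_0^\circ=(1-y^2)U_0-y(1-y)U_1\, ,\qquad
U_2^\circ=(1-y)U_2\, .
$$

By Lemma \ref{lem3}, the functions $w^{r+3}U_0^\circ$, $w^{r+3}U_1^\circ$
and $w^{r+4}U_2^\circ$ are regular. Put $A'=w^rA$ and
$A'_l=w^{r+l-1}A_l$. Since $y=u/w$, it follows that
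\begin{align*}
w^{r+1}U_1\,&=\,wA'_1-A'_2\, ,\\
w^{r+1}U_0\,&=\,(w+t^2u)A'-A'_2\, ,\\
w^{r+3}U_2\,&=\,w^2A'_2-t^2(w+u)(1+wu)A'+t^2uA'_1
\end{align*}
are regular. At $w=0$ these three linear forms are linearly independent.
Hence $A'$ is regular.
\end{proof}

Let $k_l$ be the number of $i$ with $j_i=l$, and put
\begin{align*}
{\mathcal E}^{\bf j}(t,u)\,=\,\sum_{v^2=t^2}\Big(
&\big(2(1-v)(1-u)(1+vu)\big)^{2g-2}(2-v+vu)^{k_1}(v-vu+2v^2u)^{k_2}\\
&+\big(2(1-v)(1+u)(1-vu)\big)^{2g-2}(v+vu)^k\Big)\, .
\end{align*}

\begin{theorem}\label{thm2}
For ${\bf j}\in\{1,2\}^k$, with $k\geq0$, and in the notation of
\eqref{br},
\begin{align*}
w^r{\mathcal L}^{\bf j}(t^2/w^2,\,u/w)\,=\,{\mathcal E}^{\bf j}(t,u)
&-\big\langle P\zeta(qy^2)(1+qzy)^k\ \big|\ w^2=t^2\big\rangle\\
&-\big\langle Py^{2-2g}\zeta(y^2)(1+qzy)^k\ \big|\ w^2=t^2u^2\big\rangle\\
&-\big\langle P\zeta(qz)(1+y)^k(qz)^r\ \big|\ w^2=u^2\big\rangle\, .
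\end{align*}
\end{theorem}

\begin{proof}
By Lemma \ref{lem5} and Propositions \ref{prop4} and \ref{prop5}, we need
only find the value at $w=1$. The formula \eqref{frob} applies to
$H^{\bf j}$, with $\Gamma=\{\pm1\}$. For $\rho=\pm1$, set $q=1$ in
\eqref{zag}, with $\chi=\rho$ for even $\delta$ and $\chi=0$ for odd
$\delta$. In both cases the result is
$\sum_{i=0}^\delta(-\rho u)^i/((1-u)(1-\rho u))$. So for the trivial
character $\psi$,
$$
1/F_{\rho,\psi}\,=\,(1-u)(1-\rho u)G_0\, ,\qquad
G_0\,=\,(1-t)(1+\rho tu)\, .
$$
The other character replaces $t$ by $-t$. The first two relations in
\eqref{rel2} give $1+t^2u-f_2=G_0$ and $f_1-f_2=(1+\rho)G_0$. At $w=1$ we
have $\zeta(y)=(1-u)^{2g-2}$. Dividing by this, we obtain
${\mathcal E}^{\bf j}$.
\end{proof}

We now remove the section $v$.

\begin{proposition}\label{prop6}
Let $G={\rm SO}(5,{\mathbb C})$ and $\lambda=(0,1)$. For a class $\tau$,
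with $\bf j$ and $n$ as in Section \ref{sec2},
$$
R_\tau\,=\,2\lim_{y\to1}\,(y-1)\Big(\frac{H^{\bf j}_n(y)}{P}
+y^n\zeta(y^2)\sum_{\nu\in\tau,\ \alpha_1(\nu)<0}
T_{\alpha_1+\alpha_2}(\nu)\,y^{-\alpha_1(\mu)}\Big)\, .
$$
\end{proposition}

The function $T_{\alpha_1+\alpha_2}$ does not change when $\mu$ varies
within the class. So the last sum consists of $2^k$ geometric series with
ratio $y$.

\begin{proof}
Let $N_d$ be the class of the stack of $(L,V,\theta,\ell_i)$ with
$\deg V=d$ whose associated pair is counted by $R_\tau$. It depends only on
the parity of $d$, and $N_0+N_1=PR_\tau$. For large $d$, adding a nonzero
section $v$ gives the class $N_d(q^{d+2-2g}-1)$.

Take any $(L,V,\theta,\ell_i,v)$ with $s\neq0$ and $v\neq0$. Call a
$\theta$--invariant line subbundle $L_1\subset V$ \textit{bad} if its
degree $\nu$ satisfies $\alpha_1(\nu)>0$. At most one invariant subbundle
is bad, and at most one contains $v$. The pair is counted by $R_\tau$ when
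none is bad, and $v\wedge\theta v\neq0$ when none contains $v$. Hence
$$
N_d(q^{d+2-2g}-1)\,=\,[{\mathcal H}^{\bf j}_{n,d+n}]+X_d-X'_d\, .
$$
Here $X_d$ counts the objects with an invariant $L_1$ that contains $v$ and
is not bad. Likewise $X'_d$ counts those with a bad $L_1$ that does not
contain $v$.

Let $d_1=\deg L_1$, so that $d=2d_1-\alpha_1(\mu)$. The count of extensions
in the proof of Proposition \ref{prop1} shows that $(d_1,\nu)$ contributes
$PS_{d_1}T_{\alpha_1+\alpha_2}(\nu)$ to $X_d$. For large $d$, it
contributes $PS_{d-d_1}q^{d_1+1-g}T_{\alpha_1+\alpha_2}(\nu)$ to $X'_d$.

Multiply by $y^{d+n}$ and sum over large $d$. Up to a polynomial, the
series of the $X'_d$ is a polynomial multiple of $\zeta(qy^2)/(1-qy)$, so
it has no pole at $y=1$. The left hand side has residue $(N_0+N_1)/2$ at
$y=1$. Comparing residues proves the proposition.
\end{proof}

\section{The Betti numbers}\label{sec5}

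\begin{theorem}\label{thm3}
Let $G$ be ${\rm SO}(5,{\mathbb C})$ or $G_2$, let $g,k\geq1$, and let the
weights satisfy \eqref{gen}. Then
\begin{align*}
\sum_ib_i({\mathcal M})(-w)^{2N-i}\,=\;&[{\mathcal N}]
+\sum_{\nu\in{\mathbb R}_{<0}\alpha_1+{\mathbb R}_{<0}\alpha_2}
S_{d_{\alpha_1}(\nu)}S_{d_{\alpha_2}(\nu)}\\
&+\sum_{\lambda\in\Sigma}\ \sum_{(\tau,\lambda)<0}q^{\iota(\tau)}
\Big(R_\tau+C_\tau\big(-(\tau,\lambda)\big)\Big)\, .
\end{align*}
Here $[{\mathcal N}]$ is given by \eqref{bun}, the exponent $\iota$ by
Lemma \ref{lem1}, and $C_\tau$ by \eqref{W}. According as
$\dim{\mathfrak g}_1$ is $1$, $2$, $3$ or $4$, the term $R_\tau$ is
\begin{enumerate}
\item $B_\tau S_{d_\beta}$, where $\Phi_\lambda=\{\beta\}$ and $B_\tau$ is
given by \eqref{bt};

\item zero;

\item the limit in Proposition \ref{prop6}, where
$H^{\bf j}=\zeta(y){\mathcal L}^{\bf j}$ is given by Theorem \ref{thm2} and
$n$ by \eqref{n3};

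\item the coefficient of $z^n$ in $Z^{\bf j}$, where $Z^{\bf j}$ is given
by Theorem \ref{thm1} and $n$ by \eqref{n4}.
\end{enumerate}
The displayed sums have finitely many nonzero terms.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem1} to the list of critical sets in Section \ref{sec1}.
For $\lambda\in\Sigma$, the critical sets of class $\tau$ are empty unless
$(\tau,\lambda)<0$, and then their total class is
$R_\tau(-(\tau,\lambda))$. Proposition \ref{prop1} now gives the formula.
The values of $R_\tau$ were found in Sections \ref{sec2}, \ref{sec3} and
\ref{sec4}. A nonzero term requires $n\geq0$, or $d_\beta\geq0$ for the
roots $\beta$ that occur in it. In each of the cones over which we sum,
this leaves finitely many terms.
\end{proof}

We record the computation for $g=k=1$. Put $J=(1-w)^2$. For $G_2$, the
contribution of each $\lambda$ is the following.
$$
\begin{array}{c|l}
0 & 1+3w^2-2w^3+6w^4-6w^5+8w^6-6w^7+6w^8-2w^9+3w^{10}+w^{12}\\
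(1,1) & 12+J(12+q)\\
(\frac12,0) & 3(1+q)^2\\
(0,\frac12) & 2(1+q)(1+q+q^2)\\
(1,0) & 2J(1+q)\\
(\frac13,0) & Jq(2+q)\\
(0,1) & 36-24w+42w^2-12w^3+8w^4-4w^5+2w^6
\end{array}
$$
For ${\rm SO}(5,{\mathbb C})$, the contributions are twice the following.
$$
\begin{array}{c|l}
0 & 1+3w^2-2w^3+4w^4-2w^5+3w^6+w^8\\
(1,1) & 4+3J\\
(\frac12,0) & (1+q)^2\\
(1,0) & J(1+q)\\
(0,1) & (10+J)(1+q)
\end{array}
$$
Adding these gives the two polynomials in Theorem \ref{main}.

\begin{remark}
{\rm The Euler characteristics in these two examples are $96$ and $72$.
They agree with the values obtained, independently of this paper, by
applying Frobenius' formula for the groups $G({\mathbb F}_q)$ to the
corresponding character varieties and setting $q=1$.}
\end{remark}

\begin{thebibliography}{DWWW}

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, The Yang--Mills equations over
Riemann surfaces, \textit{Philos. Trans. Roy. Soc. London} A \textbf{308}
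(1983).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux
pervers, \textit{Ast\'erisque} \textbf{100} (1982).

\bibitem[BGM]{BGM} O. Biquard, O. Garc\'{\i}a-Prada and I. Mundet i Riera,
Parabolic Higgs bundles and representations of the fundamental group of a
punctured surface into a real group, \textit{Adv. Math.} \textbf{372}
(2020).

\bibitem[BR]{BR} I. Biswas and S. Ramanan, An infinitesimal study of the
moduli of Hitchin pairs, \textit{J. London Math. Soc.} \textbf{49} (1994).

\bibitem[BW]{BW} I. Biswas and G. Wilkin, Morse theory for the space of
Higgs $G$--bundles, \textit{Geom. Dedicata} \textbf{149} (2010).

\bibitem[BY]{BY} H. U. Boden and K. Yokogawa, Moduli spaces of parabolic
Higgs bundles and parabolic $K(D)$ pairs over smooth curves, I,
\textit{Internat. J. Math.} \textbf{7} (1996).

\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo
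and T. P\u{a}durariu, Cohomology of symmetric stacks, arXiv:2502.04253.

\bibitem[Ch]{Ch} K. Chang, Hurwitz spaces, Nichols algebras, and Igusa zeta
functions, preprint (2023).

\bibitem[DK]{DK} V. I. Danilov and A. G. Khovanskii, Newton polyhedra and
an algorithm for computing Hodge--Deligne numbers, \textit{Math. USSR Izv.}
\textbf{29} (1987).

\bibitem[DWWW]{DWWW} G. Daskalopoulos, J. Weitsman, R. Wentworth and
G. Wilkin, Morse theory and hyperk\"ahler Kirwan surjectivity for Higgs
bundles, \textit{J. Differential Geom.} \textbf{87} (2011).

\bibitem[DW]{DW} B. Datskovsky and D. J. Wright, The adelic zeta function
associated to the space of binary cubic forms, II: Local theory,
\textit{J. Reine Angew. Math.} \textbf{367} (1986).

\bibitem[DP]{DP} A. Dey and R. Parthasarathi, On Harder--Narasimhan
reductions for Higgs principal bundles, \textit{Proc. Indian Acad. Sci.
Math. Sci.} \textbf{115} (2005).

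\bibitem[DiP]{DiP} A. Diaconu and V. Pa\c{s}ol, Moduli of hyperelliptic
curves and multiple Dirichlet series, preprint (2018).

\bibitem[Fa]{Fa} G. Faltings, Stable $G$--bundles and projective
connections, \textit{J. Algebraic Geom.} \textbf{2} (1993).

\bibitem[FHW]{FHW} T. Finis, W. Hoffmann and S. Wakatsuki, The subregular
unipotent contribution to the geometric side of the Arthur trace formula
for the split exceptional group $G_2$, in \textit{Geometric aspects of the
trace formula}, Springer, 2018.

\bibitem[FF]{FF} B. Fisher and S. Friedberg, Double Dirichlet series over
function fields, \textit{Compos. Math.} \textbf{140} (2004).

\bibitem[GGM]{GGM} O. Garc\'{\i}a-Prada, P. B. Gothen and V. Mu\~noz, Betti
numbers of the moduli space of rank $3$ parabolic Higgs bundles,
\textit{Mem. Amer. Math. Soc.} \textbf{187} (2007).

\bibitem[GHS]{GHS} O. Garc\'{\i}a-Prada, J. Heinloth and A. Schmitt, On the
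motives of moduli of chains and Higgs bundles, \textit{J. Eur. Math. Soc.}
\textbf{16} (2014).

\bibitem[Go]{Go} P. B. Gothen, The Betti numbers of the moduli space of
stable rank $3$ Higgs bundles on a Riemann surface, \textit{Internat. J.
Math.} \textbf{5} (1994).

\bibitem[GO]{GO} P. B. Gothen and A. G. Oliveira, Rank two quadratic pairs
and surface group representations, \textit{Geom. Dedicata} \textbf{161}
(2012).

\bibitem[Hi]{Hi} N. J. Hitchin, The self--duality equations on a Riemann
surface, \textit{Proc. London Math. Soc.} \textbf{55} (1987).

\bibitem[HW]{HW} W. Hoffmann and S. Wakatsuki, On the geometric side of the
Arthur trace formula for the symplectic group of rank $2$, \textit{Mem.
Amer. Math. Soc.} \textbf{255} (2018).

\bibitem[KNWG]{KNWG} M. Kamgarpour, G. Nam, B. Whitbread and S. Giannini,
Counting points on generic character varieties, preprint (2024).

\bibitem[Ki]{Ki} F. C. Kirwan, \textit{Cohomology of quotients in
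symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[Me1]{Me1} A. Mellit, Poincar\'e polynomials of moduli spaces of
Higgs bundles and character varieties (no punctures), \textit{Invent.
Math.} \textbf{221} (2020).

\bibitem[Me2]{Me2} A. Mellit, Poincar\'e polynomials of character
varieties, Macdonald polynomials and affine Springer fibers, \textit{Ann.
of Math.} \textbf{192} (2020).

\bibitem[Sa]{Sa} W. Sawin, General multiple Dirichlet series from perverse
sheaves, \textit{J. Number Theory} \textbf{262} (2024).

\bibitem[Sc]{Sc} O. Schiffmann, Indecomposable vector bundles and stable
Higgs bundles over smooth projective curves, \textit{Ann. of Math.}
\textbf{183} (2016).

\bibitem[Sm]{Sm} A. H. W. Schmitt, \textit{Geometric invariant theory and
decorated principal bundles}, European Mathematical Society, 2008.

\bibitem[Sh]{Sh} T. Shintani, On Dirichlet series whose coefficients are
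class numbers of integral binary cubic forms, \textit{J. Math. Soc. Japan}
\textbf{24} (1972).

\bibitem[Su]{Su} T. Su, The $P=W$ conjecture for reductive groups,
arXiv:2611.39492.

\bibitem[TW]{TW} C. Teleman and C. Woodward, Parabolic bundles, products of
conjugacy classes, and Gromov--Witten invariants, \textit{Ann. Inst.
Fourier} \textbf{53} (2003).

\bibitem[Th]{Th} M. Thaddeus, Stable pairs, linear systems and the Verlinde
formula, \textit{Invent. Math.} \textbf{117} (1994).

\bibitem[Za]{Za} D. Zagier, Modular forms whose Fourier coefficients
involve zeta--functions of quadratic fields, in \textit{Modular functions
of one variable VI}, Lecture Notes in Math. \textbf{627}, Springer, 1977.

\end{thebibliography}

\end{document}
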